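\documentclass{amsart}
\usepackage{amssymb}

\newcommand\R{{\mathbf R}}
\newcommand\X{{\mathcal X}}
\newcommand\B{{\mathcal B}}
\renewcommand\L{{\mathcal L}}
\newcommand\bu{{\mathbf u}}
\newcommand\bm{{\mathbf m}}
\newcommand\be{{\mathbf e}}
\newcommand\sa{{\mathsf a}}
\newcommand\sd{{\mathsf d}}
\newcommand\uA{{\underline A}}
\newcommand\uD{{\underline D}}
\newcommand\eps{\varepsilon}
\newcommand\loc{{\operatorname{loc}}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\div{\operatorname{div}}
\newcommand\curl{\operatorname{curl}}
\newcommand\dist{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Growth of Sobolev norms for Maxwell-Klein-Gordon]{Polynomial growth of Sobolev norms for the Maxwell-Klein-Gordon equation}
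\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the massless Maxwell-Klein-Gordon equations on $\R^{1+3}$ have smooth finite energy solutions whose gauge-invariant $H^s$ norms exceed $t^{cs}$, for every large $s$ and all large $t$. The data of such solutions are dense, so they can be arbitrarily small. For Baire generic data the same growth occurs along a sequence of times. This is a counterpart to the polynomial upper bounds of Klainerman-Machedon and Keel-Roy-Tao. We construct an exact solution which acts as a harmonic waveguide, and use weak Maxwell pulses to drive a wave packet up a ladder of bound states of this waveguide. The main difficulty is that the pulses might amplify low frequency errors exponentially, by creating pairs of opposite charges. We rule this out using conservation of charge and a dispersive estimate for the inverted oscillator.
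\end{abstract}

\maketitle \setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

\subsection{The (MKG) system}

Let $A$ be a real one-form and $\phi$ a complex function on Minkowski space $\R^{1+3}$, with signature $(-,+,+,+)$. Put $D_\alpha:=\partial_\alpha+iA_\alpha$ and $F:=dA$. We study the massless Maxwell-Klein-Gordon equations
\begin{equation*}\tag{MKG}
\partial^\beta F_{\alpha\beta}=J_\alpha:=\Im(\phi\overline{D_\alpha\phi}),\qquad D^\alpha D_\alpha\phi=0 .
\end{equation*}
They are conformally invariant, and are preserved by the gauge transformations $(A,\phi)\mapsto(A-d\lambda,e^{i\lambda}\phi)$. We write $\uA$ and $\uD$ for the spatial parts of $A$ and $D$, and set $E_j:=F_{0j}$, $\Pi:=D_0\phi$. The Hamiltonian
$$\frac12\int_{\R^3}|E|^2+|\curl\uA|^2+|\Pi|^2+|\uD\phi|^2\,dx$$
is conserved, non-negative, and subcritical with respect to scaling.

A \emph{data set} is a quadruple $\bu=(\uA,E,\phi,\Pi)$ of smooth functions on $\R^3$ obeying the Gauss law $\div E=\Im(\phi\overline\Pi)$. For $m\geq0$ define
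\begin{align*}
\dist_m(\bu,\bu'):={}&\|(\uA-\uA',\phi-\phi')\|_{L^6}\\
&+\big\|\big(\nabla_x(\uA-\uA'),\,E-E',\,\Pi-\Pi',\,\uD\phi-\uD'\phi'\big)\big\|_{H^m}.
\end{align*}
Let $\X$ consist of the data sets which are in the Coulomb gauge $\div\uA=0$ and have $\dist_m(\bu,0)<\infty$ for all $m$. These are the data whose energies of all orders are finite. The distances $\dist_m$ make $\X$ a completely metrisable space, and convergence in $\X$ implies convergence in $C^\infty_\loc$. Each element of $\X$ generates a global smooth solution, and the gauge-invariant norms $\|\uD^s\phi(t)\|_{L^2_x}$, $s=1,2,\ldots$, of this solution are finite at every time (see Section \ref{notation-sec}). The Hamiltonian bounds the first of them. Our subject is the behaviour of the others as $t\to\infty$.

\subsection{Prior results}

Global regularity for (MKG) is due to Eardley and Moncrief \cite{em}. The following quantitative statement is in Keel, Roy and Tao \cite{krt}, who attribute the range $s\geq1$ to Klainerman and Machedon \cite{km}.

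\begin{theorem}[\cite{km}, \cite{krt}]\label{upper}
Let $s>\sqrt3/2$. Coulomb gauge data obeying the constraint equations, with $(\uA,\phi)\in H^s$ and $\nabla_{t,x}(A,\phi)\in H^{s-1}$, generate a global solution in the same class. Its norm at time $t$ is $O(\langle t\rangle^{C(s)})$, with a constant depending on $s$ and on the norm of the data.
\end{theorem}

Gavrus \cite{gavrus} has sketched how to extend global well-posedness to $s>5/6$, and the local theory reaches $s>1/2$ \cite{ms}.

Bounds of this kind come from iterating a local estimate, and they leave open whether any energy actually moves to high frequencies. On Euclidean space one might expect dispersion to prevent this. Indeed, Yang and Yu \cite{yy} have shown that large solutions of (MKG) decay when the data lie in suitable weighted spaces.

For Hamiltonian equations in general, the existence of solutions with unbounded Sobolev norms, and their rate of growth, is a problem of Bourgain \cite{bourgain}. For the cubic Schr\"odinger equation, large finite growth was found on $\mathbf T^2$ in \cite{ckstt}, \cite{gk}, and unbounded orbits on $\R\times\mathbf T^2$ in \cite{hptv}. Chen has recently constructed infinite cascades for this equation on $\mathbf T^2$ \cite{chen1} and for the half-wave equation on the line \cite{chen2}. Polynomial growth occurs for the integrable Szeg\H o equation on the line \cite{pocovnicu}. In all these examples dispersion is weakened, either by a compact direction or by the degeneracy of the linear part.

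\subsection{Main result}

We show that (MKG) has cascades at a polynomial rate, in spite of the full dispersion of three-dimensional waves.

\begin{theorem}\label{main}
There are absolute constants $c>0$ and $s_0$ with the following properties.
\begin{itemize}
\item[(i)] For a dense set of data in $\X$, the solution obeys
$$\lim_{t\to+\infty}t^{-cs}\|\uD^s\phi(t)\|_{L^2_x}=\infty\quad\text{for all integers }s\geq s_0.$$
\item[(ii)] For a dense $G_\delta$ set of data in $\X$, the same holds with $\limsup$ in place of $\lim$.
\end{itemize}
\end{theorem}

In particular, such solutions occur in every neighbourhood of the vacuum, and the generic solution does not scatter in high Sobolev norms. We are not aware of any earlier proof that these norms can be unbounded for (MKG).

\begin{remark}
The theorem has three limitations. We do not compute $s_0$ or $c$, and our argument does not reach exponents $s$ close to $1$. We do not lower the regularity threshold in Theorem \ref{upper}. Finally, the space $\X$ does not control the supercritical norm $\|(\uA,\phi)\|_{L^2}$, and our construction needs this norm to be large. So we say nothing about square integrable data. The regime we work in, with small Hamiltonian and no $L^2$ control, is the one in which the almost conservation law of \cite{krt} is applied.
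\end{remark}

Here is an informal description of the proof. In null coordinates $(u,v,y)\in\R\times\R\times\R^2$, the connection $|y|^2dv$ turns the equation for a wave $e^{-iku}\varphi(v,y)$ into a two-dimensional harmonic oscillator of mass $k/2$, with time $v$. We realise this connection, approximately, by an exact solution of (MKG) that we call the \emph{channel}. After a Lorentz boost its energy is very small.

The $N$-th bound state of the oscillator has a group velocity independent of $N$ if we take $k=N^{2/3}$. Consecutive states of this \emph{ladder} therefore stay together for a very long time, and a very weak free Maxwell pulse can convert one into the next. Each pulse has frequency $O(1)$, but $\Lambda$ of them raise the frequency of a wave packet to $\Lambda^{2/3}$, in a time polynomial in $\Lambda$.

A direct use of Gronwall's inequality would lose an exponential of a power of $\Lambda$ in the presence of the pulses, which is far too much. We obtain a polynomial bound as follows. Conservation of charge shows that the number of particles can only increase through the creation of pairs. One member of each pair is repelled by the channel, and leaves too quickly for the process to build up.

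Several ingredients have precedents. The mechanism is related to the ion-channel laser and to direct laser acceleration in plasma physics \cite{wsd}, \cite{psm}. Growth for the harmonic oscillator under a prescribed resonant forcing is studied in \cite{delort}, \cite{fr}; here the trap and the forcing must themselves solve the equation. The channel is a nonlinear version of the Gaussian beams of \cite{britt}, and we magnify it near its axis in the manner of a Penrose limit. For the passage from finite growth to unbounded orbits, compare Hani \cite{hani}.

\subsection{Organisation of the paper}

Section \ref{notation-sec} fixes notation and records two standard lemmas. In Section \ref{reduction-sec} we reduce Theorem \ref{main} to a statement about a single finite cascade, Proposition \ref{main-prop}. The channel is constructed in Section \ref{channel-sec}, and the pulses and the wave packet in Section \ref{ladder-sec}. The key linear estimate is proved in Section \ref{linear-sec}. In Section \ref{nonlinear-sec} we use it to control the true solution, and in Section \ref{end-sec} we finish the proof of Proposition \ref{main-prop}.

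\section{Notation}\label{notation-sec}

Throughout, $\Lambda$ is a large integer and
\begin{equation}\label{params}
T:=\Lambda^{C_1},\quad U:=\Lambda T,\quad L:=T^{3/5},\quad\delta:=T^{-C_2},\quad\eps:=\delta^2,\quad\kappa:=\eps^{10},
\end{equation}
where $C_1,C_2$ are large absolute constants. In a factor $\Lambda^C$ or $T^C$, the exponent $C$ does not depend on $C_1$, $C_2$ or the number of derivatives being estimated. Thus $C_1$ and $C_2$ can be chosen last. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on all of these, but not on $\Lambda$. We write $X\lessapprox Y$ for $X\lesssim\Lambda^CY$. A quantity is \emph{negligible} if it is $O(T^{-j})$ for every $j$.

Fix an even bump function $\chi_0$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\chi(u,y):=\chi_0(2u/U)\chi_0(2|y|/U)$.

Most of the argument takes place in the \emph{working coordinates}
$$u:=\tfrac12(t-x_3),\qquad v:=\tfrac\kappa2(t+x_3),\qquad y:=\sqrt\kappa\,(x_1,x_2),$$
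with the metric $-4\,du\,dv+|dy|^2$. This is $\kappa$ times the original metric. So (MKG) keeps its form, provided the one-form $A$ is left unchanged and the physical scalar field is taken to be $\sqrt\kappa$ times the working one. The symbols $\nabla$, $\Delta$ and $\nabla^\perp=(-\partial_{y_2},\partial_{y_1})$ refer to $y$, and $\Box=-\partial_u\partial_v+\Delta$. We have
\begin{equation}\label{convert}
\partial_t=\tfrac12(\partial_u+\kappa\partial_v),\quad\partial_{x_3}=-\tfrac12(\partial_u-\kappa\partial_v),\quad\nabla_{x_1,x_2}=\sqrt\kappa\,\nabla,\quad dx=2\kappa^{-1}du\,dy.
\end{equation}
The initial slice $\{t=0\}$ is $\Sigma:=\{v=-\kappa u\}$. Let $\B\subset\Sigma$ be the Euclidean ball cut out by the causal past of the point $(u,v,y)=(T^2,T^2,0)$. Its domain of dependence contains
$$\Omega:=\{v+\kappa u\geq0,\ v\leq5T,\ |u|\leq U,\ |y|\leq3U\}.$$

For a data set in an arbitrary gauge, we write, in physical coordinates,
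$$\|\bu\|_m:=\|(E,\curl\uA,\Pi,\uD\phi)\|_{H^m}.$$

The Gauss law will be restored after truncations by the following well-known device (compare \cite{ot}).

\begin{lemma}[Exterior solution of the divergence equation]\label{div-lemma}
If $\varrho\in C_c^\infty(\R^3)$ vanishes on a ball of radius at least $1$, then there is a smooth $E$ vanishing on that ball with $\div E=\varrho$ and $\|E\|_{H^m}\lesssim\|\varrho\|_{W^{m,6/5}}$ for all $m$.
\end{lemma}

\begin{proof}
Put the centre of the ball at the origin. By a partition of unity homogeneous of degree zero, we may assume that $\varrho$ is supported in a cone of half-angle $\pi/8$. Convolve $\varrho$ with $\omega(x/|x|)x/|x|^3$, where $\omega$ is smooth, has integral one on the sphere, and is supported in the same cone. This kernel has divergence $\delta_0$. The convolution vanishes on the ball, because $|x+x'|\geq|x|$ for $x,x'$ in the cone. The bound follows from the Hardy-Littlewood-Sobolev inequality.
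\end{proof}

\begin{lemma}[Smooth Cauchy theory]\label{cauchy}
Every data set generates a smooth solution on $\R^{1+3}$. On the domain of dependence of a ball, the solution is determined up to gauge by the data on that ball. The moduli of the covariant derivatives of $\phi$ and $F$ depend continuously, locally uniformly in spacetime, on the data in $C^\infty_\loc$.
\end{lemma}

\begin{proof}
In the Lorenz gauge, (MKG) is a semilinear system of wave equations. This gives finite speed of propagation, uniqueness, and continuous dependence near any given smooth solution. For existence, cut the data off outside a large ball, restore the Gauss law by Lemma \ref{div-lemma}, pass to the Coulomb gauge and apply Theorem \ref{upper} for all large $s$. Then let the ball exhaust $\R^3$.
\end{proof}

If $\bu\in\X$, then by Sobolev embedding all components of $\bu$ and their derivatives are bounded and tend to zero at infinity. The translates of $\bu$ are therefore precompact in $C^\infty_\loc$. By Lemma \ref{cauchy}, all covariant derivatives of $\phi$ and $F$ are bounded on each slab $|t|\leq t_0$. The energy inequalities for the covariantly differentiated equations are then linear with bounded coefficients, and show that $\|\uD^s\phi(t)\|_{L^2_x}$ is finite.

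\section{Growth of Sobolev norms: preliminary reduction}\label{reduction-sec}

We shall deduce Theorem \ref{main} from the following proposition.

\begin{proposition}[Finite cascade]\label{main-prop}
There are absolute constants $C_*,s_0$, and for each large $\Lambda$ a data set $\bm_\Lambda\in\X$, with the following properties.
\begin{itemize}
\item[(i)] The components $\phi,\Pi$ of $\bm_\Lambda$ are compactly supported, and $\uA\in W^{m,3}$ for all $m$.
\item[(ii)] $\dist_m(\bm_\Lambda,0)\lesssim\Lambda^{-2}$ for every $m$.
\item[(iii)] If $s\geq s_0$ is an integer and $\Lambda$ is large depending on $s$, the solution obeys
\end{itemize}
\begin{equation}\label{big}
\|\uD^s\phi(t)\|_{L^2_x}>\Lambda^{s/2}\quad\text{for all }t\in[3\Lambda^{C_*},4\Lambda^{C_*}].
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{main-prop}]
Let $\mathcal O_{s,\Lambda}$ be the set of data sets for which \eqref{big} holds. It is translation invariant. It is also open in $C^\infty_\loc$: by compactness of the time interval, \eqref{big} already holds with the norm taken over some fixed ball, and Lemma \ref{cauchy} applies.

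Let $\bu=(\uA,E,\phi,\Pi)\in\X$, and let $(\uA^x,E^x,\phi^x,\Pi^x)$ be the translate of $\bm_\Lambda$ by $x$. Add these two quadruples, and add to the electric field the further term
$$\nabla_x\Delta_x^{-1}\Im(\phi\overline{\Pi^x}+\phi^x\overline\Pi).$$
The result $\bu\oplus_x\bm_\Lambda$ lies in $\X$. As $|x|\to\infty$, the further term and the cross terms $\uA\phi^x$, $\uA^x\phi$ tend to zero in every $H^m$. This follows from (i) and the decay of $\bu$; for $\uA^x\phi$ we use $\phi\in W^{m,6}$. Hence, as $|x|\to\infty$:
\begin{itemize}
\item $\dist_m(\bu\oplus_x\bm_\Lambda,\bu)\to\dist_m(\bm_\Lambda,0)$;
\item $\bu\oplus_x\bm_\Lambda\to\bu$ in $C^\infty_\loc$;
\item the translate of $\bu\oplus_x\bm_\Lambda$ by $-x$ tends to $\bm_\Lambda$ in $C^\infty_\loc$.
\end{itemize}

Let $\mathcal O_\Lambda$ be the intersection of those $\mathcal O_{s,\Lambda}$, $s\leq\Lambda$, which contain $\bm_\Lambda$. Fix a large $\Lambda_1$, put $\bu_{\Lambda_1}:=\bu$, and for $\Lambda>\Lambda_1$ define $\bu_\Lambda:=\bu_{\Lambda-1}\oplus_x\bm_\Lambda$ recursively. We take $|x|$ so large that $\bu_\Lambda\in\mathcal O_\Lambda$, that $\dist_m(\bu_\Lambda,\bu_{\Lambda-1})\lesssim\Lambda^{-2}$ for $m\leq\Lambda$, and that $\bu_\Lambda\in\mathcal N_{\Lambda'}$ for $\Lambda_1<\Lambda'<\Lambda$. Here $\mathcal N_{\Lambda'}$ is an open $C^\infty_\loc$ neighbourhood of $\bu_{\Lambda'}$, chosen at step $\Lambda'$, whose closure lies in $\mathcal O_{\Lambda'}$.

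The sequence $\bu_\Lambda$ converges in $\X$. Its limit lies in every $\mathcal O_\Lambda$ with $\Lambda>\Lambda_1$, and is as close to $\bu$ as we please if $\Lambda_1$ is large. The intervals in \eqref{big} cover all large times, so part (i) of the theorem holds with $c=1/(4C_*)$. The set $\X\cap\bigcap_{s\geq s_0}\bigcap_n\bigcup_{\Lambda\geq n}\mathcal O_{s,\Lambda}$ is a $G_\delta$ containing all these limits, which gives part (ii).
\end{proof}

The rest of the paper proves Proposition \ref{main-prop}.

\section{The channel}\label{channel-sec}

\begin{proposition}[Exact waveguide]\label{channel}
There is a smooth solution $(A^\ell,\phi^\ell)$ of (MKG) on $\R^{1+3}$ with the following properties.
\begin{itemize}
\item[(i)] In working coordinates, $\partial_vA^\ell=0$ and $\partial_v\phi^\ell=i\eps^{-4}\phi^\ell$. For $|u|,|y|\leq3U$ we have $A^\ell_u=0$ and, for every $\alpha$,
$$|\partial^\alpha_{u,y}(A^\ell-|y|^2dv)|+|\partial^\alpha_{u,y}\phi^\ell|\lesssim\eps.$$
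\item[(ii)] On $\B$, its data agree with a data set $\bu^\ell$ for which $\uA,\phi,\Pi$ are compactly supported, $\|\uA\|_{C^m}\lesssim1$ and $\|\bu^\ell\|_m\lesssim\eps T^3$ for every $m$.
\end{itemize}
\end{proposition}

\begin{proof}
We use the \emph{channel coordinates}
\begin{equation}\label{chan-coords}
(u',v',y'):=(\eps^6u,\eps^{-4}v,\eps y)=\eps^6\big(\tfrac12(t-x_3),\tfrac12(t+x_3),x_1,x_2\big).
\end{equation}

\emph{Step 1: reduction to an ODE.} Put $\tau=\arctan u'$, $\xi=y'/\langle u'\rangle$, $r=|\xi|$ and $\sigma=v'-r^2u'/4$. Then
$$-4\,du'dv'+|dy'|^2=\langle u'\rangle^2\mathbf g,\qquad\mathbf g:=-4\,d\tau\,d\sigma-r^2d\tau^2+|d\xi|^2.$$
The metric $\mathbf g$ has zero scalar curvature and constant determinant, with $\mathbf g^{\tau\tau}=0$, $\mathbf g^{\tau\sigma}=-1/2$ and $\mathbf g^{\sigma\sigma}=r^2/4$. We look for a solution of (MKG) for $\mathbf g$ with connection $p\,d\sigma+q\,d\tau$ and scalar field $2\eps f$, where $p,q,f$ are real radial functions of $\xi$. Set $n:=q-r^2p/4$. The scalar equation and the two non-trivial Maxwell equations are
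\begin{gather}
\Delta_\xi f=-pnf,\qquad\Delta_\xi p=4\eps^2f^2p,\label{ode1}\\
\div_\xi(\nabla_\xi q-\tfrac12r^2\nabla_\xi p)=4\eps^2f^2(q-\tfrac12r^2p).\label{ode2}
\end{gather}
Given \eqref{ode1}, equation \eqref{ode2} is equivalent to $\Delta_\xi n=4\eps^2f^2n-p$.

\emph{Step 2: shooting.} Take the smooth radial solution with $f(0)=p(0)=1$ and $n(0)=n_0\in[-1,3]$. If $\eps=0$, then $p=1$ and $n=n_0-r^2/4$. In this case $f=e^{r^2/4}$ for $n_0=-1$, and $f=(1-r^2/2)e^{-r^2/4}$ for $n_0=3$. For small $\eps$ the solution therefore exists and is uniformly bounded on $r\leq4$, with $n(4)<-1/2$ and $n'(4)<0$. As long as it exists, $p\geq1$. For $r\geq4$ we then have $(rn')'\leq-r$, and so $-n\gtrsim r^2$.

Let $S_-$ be the set of $n_0$ for which $f$ has a zero. Let $S_+$ be the set of $n_0$ for which there is $r\geq4$ with $f>0$ on $[0,r]$ and $f'(r)>0$. Both sets are open, and $3\in S_-$, $-1\in S_+$. They are disjoint, since $(rf')'=-rpnf$ has the sign of $f$ for $r\geq4$. Choose $n_0$ in neither set.

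Then $f$ is positive, and non-increasing for $r\geq4$. So $p$ and $n$ solve linear equations with bounded coefficients, and the solution is global. From $\Delta_\xi f\gtrsim r^2f$ for $r\geq4$ we get first $f\to0$, and then $f\lesssim e^{-c_0r^2}$ by the maximum principle. By Gronwall's inequality, $p$ and $n$ grow at most polynomially. Differentiating the equations, we find that $f$ is a Schwartz function, uniformly in $\eps$. Integrating \eqref{ode1} and \eqref{ode2} over discs now shows that, uniformly in $\eps$,
\begin{equation}\label{symbols}
\eps^{-2}\nabla_\xi p\text{ is a symbol of order }-1,\qquad\eps^{-2}\nabla_\xi q\text{ is a symbol of order }1.
\end{equation}
By conformal and gauge invariance,
\begin{equation}\label{chan-sol}
A=(p-1)\,d\sigma+(q-n_0)\,d\tau,\qquad\phi=2\eps\langle u'\rangle^{-1}e^{i(\sigma+n_0\tau)}f
\end{equation}
is a smooth solution of (MKG) in the channel coordinates.

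\emph{Step 3: proof of (i).} In working coordinates the scalar field \eqref{chan-sol} is multiplied by $\eps$, and $A_v=\eps^{-4}(p-1)$. By \eqref{ode1}, the even function $\eps^{-2}(p-1)-r^2$ vanishes to fourth order at the origin. Also $r^2=\eps^2|y|^2/(1+\eps^{12}u^2)$. So for $|u|,|y|\leq6U$, the functions $A_v-|y|^2$, $A_u$, $A_y$, $\phi$ and all their $(u,y)$-derivatives are $O(\eps^2T^C)$. Apply the gauge transformation
$$\lambda=\chi_0(u/3U)\chi_0(|y|/3U)\int_0^uA_u\,du.$$
This proves (i). The function $\lambda$ is $O(\eps)$ with all its derivatives, and on $\Sigma$ it is supported inside $\B$. It can therefore be ignored in the proof of (ii).

\emph{Step 4: proof of (ii).} Let $\L:=12\eps^{-4}T^2$. On $\B$ we have $|u'|\leq\L$ and $|y'|^2\leq\L\langle u'\rangle$. So the cutoff
$$\Xi:=\chi_0(u'/\L)\,\chi_0\big(|y'|^2/(\L\langle u'\rangle)\big)$$
equals $1$ on $\B$. On its support, $\langle r\rangle^2\lesssim\L/\langle u'\rangle$, and the cross-section at fixed $u'$ has area $O(\L\langle u'\rangle)$. Say that a function lies in $S^{a,b}$ if on this support its derivative $\partial_{u'}^j\partial_{y'}^\alpha$ is $O(\langle u'\rangle^{a-j-|\alpha|}\langle r\rangle^{b-|\alpha|})$, for all $j,\alpha$. Then $\Xi\in S^{0,0}$. By \eqref{symbols}, after division by $\eps^2\log\L$,
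$$A_{u'}\in S^{0,2},\qquad A_{y'}\in S^{0,1},\qquad A_{v'}\in S^{0,0}.$$
With the same normalisation, all components of $dA$ and of $d(\Xi A)$ lie in $S^{-1,1}$, and $F_{u'v'}\in S^{-1,0}$. The fields $\phi$, $D_\alpha\phi$ and all their derivatives are $O(\eps\langle u'\rangle^{-1}\langle r\rangle^{-10})$.

Multiply all four components of the data by $\Xi$. In channel coordinates, the resulting electric and magnetic fields have squared $H^m$ norm
$$\lesssim\eps^4\log^2\L\int\L\langle u'\rangle\cdot\L\langle u'\rangle^{-3}\,du'\lesssim\eps^4\L^2\log^2\L.$$
The resulting $\Pi$ and $\uD\phi$ have $H^m$ norm $O(\eps\L^{1/2})$. The error in the Gauss law is $(\Xi^2-\Xi)J_0-\nabla_x\Xi\cdot E$. It vanishes on $\B$, and it is $O(\eps^2\langle u'\rangle^{-2}\log\L)$ with all its derivatives. So its $W^{m,6/5}$ norm is $O(\eps^2\L^{5/6}\log\L)$, and we remove it by Lemma \ref{div-lemma}.

Undoing the dilation in \eqref{chan-coords} multiplies these norms by at most $\eps^3$, and $\eps^5\L\log\L+\eps^4\L^{1/2}\lesssim\eps T^3$. It multiplies the $C^m$ norm of $\uA$, which is $O(\eps^2\L\log\L)$, by at most $\eps^6$. This proves (ii).
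\end{proof}

\section{The ladder}\label{ladder-sec}

The wave operator of the connection $|y|^2dv$ is
$$P_0:=\Box-i|y|^2\partial_u.$$
Let $H_k:=-\Delta+k|y|^2$ for $k>0$. Its eigenvalues are $2N\sqrt k$, $N=1,2,\ldots$. The $N$-th eigenspace contains exactly one function of angular momentum $N-1$, up to scalars, namely
$$\varphi_{N,k}:=c_{N,k}(y_1+iy_2)^{N-1}e^{-\sqrt k|y|^2/2};$$
we choose $c_{N,k}>0$ so that it has unit $L^2$ norm. Put
$$k_N:=N^{2/3},\qquad\mu_N:=k_{N+1}-k_N,\qquad\varphi_N:=\varphi_{N,k_N},\qquad\varpi:=u+2v.$$
We have
\begin{equation}\label{stationary}
P_0(e^{-ik\varpi}f(y))=-e^{-ik\varpi}(H_k-2k^2)f,\qquad(H_{k_N}-2k_N^2)\varphi_N=0.
\end{equation}
We use the range $N_0\leq N\leq\Lambda$, with $N_0$ a large absolute constant.

Fix a non-zero $\hat g\in C_c^\infty(-1,1)$, and let $g(z):=\int e^{-ikz}\hat g(k)\,dk$. The wave packets
$$\Psi_N:=\int e^{-i(ku+2Nk^{-1/2}v)}\varphi_{N,k}(y)\,L\hat g(L(k-k_N))\,dk$$
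solve $P_0\Psi_N=0$ exactly, and $\|\Psi_N\|_{L^2_{u,y}}\sim L^{1/2}$.

\begin{proposition}[Approximate solution]\label{ladder}
On $\{|v|\leq5T\}$ there are a real function $Z$ and a complex function $\psi$, both smooth and supported in $|u|,|y|\leq U$, with the following properties. Put
$$\sa:=\partial_u\nabla^\perp Z,\qquad P:=P_0+2i\sa\cdot\nabla-|\sa|^2.$$
\begin{itemize}
\item[(i)] For every $\alpha$, the function $\partial^\alpha\Box Z$ is negligible, and
$$|\partial^\alpha Z|\lessapprox T^{-1}\langle y\rangle^{-1/2},\qquad\sup_v\|\partial^\alpha Z\|_{L^2_{u,y}}\lessapprox T^{-1/10}.$$
\item[(ii)] $\psi=k_{N_0}^{-1/2}\chi\Psi_{N_0}$ for $v\leq T$, and $\psi=k_\Lambda^{-1/2}\chi\Psi_\Lambda$ for $v\geq2T$.
\item[(iii)] $\sup_v\|P\psi\|_{L^2_{u,y}}\lessapprox L^{1/2}T^{-6/5}$. Moreover $\psi,\partial_u\psi,\partial_v\psi,\nabla\psi$ and $P\psi$ are $O(T^C)$ in $H^2_y$, uniformly in $u,v$.
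\end{itemize}
\end{proposition}

We identify $\sa$ with the one-form $\sa\cdot dy$. By (i) it is a free Maxwell field up to negligible errors, and $P$ is the wave operator of $|y|^2dv+\sa$.

We first check that a free wave can couple consecutive states. In polar coordinates $(r,\vartheta)$ for $y$, let $\mathcal J(y):=J_1(r)e^{i\vartheta}$, where $J_1$ is the Bessel function. Then $\Delta\mathcal J=-\mathcal J$, and $\mathcal J$ is $O(\langle y\rangle^{-1/2})$ with all its derivatives. Set $\be_N:=\nabla^\perp[\mathcal J(\sqrt2\mu_Ny)]$.

\begin{lemma}[Non-vanishing coupling]\label{coupling}
$|\langle\be_N\cdot\nabla\varphi_N,\varphi_{N+1}\rangle|\sim N^{1/3}$ for $N\geq N_0$.
\end{lemma}

\begin{proof}
With $z:=\sqrt2\mu_Nr$, the inner product equals
$$i\int\frac{N-1}{r^2}\Big[zJ_1'(z)-\Big(1-\frac{\sqrt{k_N}\,r^2}{N-1}\Big)J_1(z)\Big]\,|\varphi_N||\varphi_{N+1}|\,dy.$$
As $N\to\infty$, the measure $|\varphi_N||\varphi_{N+1}|\,dy$ has mass tending to $1$. After normalisation, the variable $r^2/N^{2/3}$ has a Gamma distribution with mean $1+O(1/N)$ and variance $O(1/N)$. Also $\sqrt2\mu_NN^{1/3}\to z_0:=2\sqrt2/3$. Since $|J_1(z)|+|zJ_1'(z)|\lesssim z$, we may pass to the limit, and the integral is $iN^{1/3}(z_0J_1'(z_0)+o(1))$. Finally $J_1'(z_0)\geq\frac12-\frac3{16}z_0^2>0$.
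\end{proof}

We can therefore choose complex numbers $p_N\lessapprox1$ such that the operators $\mathsf B_N:=2ip_N\be_N\cdot\nabla$ obey
\begin{equation}\label{mN}
\langle\mathsf B_N\varphi_N,\varphi_{N+1}\rangle=m_N:=-i\sqrt{k_Nk_{N+1}}.
\end{equation}
The operator $\mathsf B_N$ raises angular momentum by one. As $\be_N$ is divergence-free, $\mathsf B_N^*=2i\overline{p_N\be_N}\cdot\nabla$.

\begin{proof}[Proof of Proposition \ref{ladder}]
\emph{Step 1: the pulses.} Let $\theta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[1,\infty)$. For $N_0\leq N<\Lambda$ put $\theta_N(v):=\theta(\Lambda(v-T)/T-N)$. The derivatives $\theta_N'$ are supported in consecutive intervals $I_N\subset[T,2T]$. Define $\hat\beta_N$ by
$$\beta_N(u,v):=\theta_N'(v)\chi_0\Big(\frac{u-v}{T^{4/5}}\Big)=\int e^{-i(ku+\nu v)}\hat\beta_N(k,\nu)\,dk\,d\nu.$$
Then $\hat\beta_N$ is the product of a function of $k$ and a function of $k+\nu$, and one finds
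\begin{equation}\label{beta}
\int\big(1+T^{4/5}|(k,\nu)|\big)|\hat\beta_N|\lesssim\frac\Lambda T,\qquad\int|\hat\beta_N|^2\lesssim\Lambda T^{-1/5},\qquad|\partial^j\hat\beta_N|\lesssim T^{j+1}.
\end{equation}
Writing $\mu=\mu_N$, $k'=\mu+k$ and $\nu'=2\mu+\nu$, let
$$Z_N:=p_N\int\frac i{k'}e^{-i(k'u+\nu'v)}\mathcal J(\sqrt{k'\nu'}\,y)\,\chi_0\Big(\frac{4k}\mu\Big)\chi_0\Big(\frac{4\nu}\mu\Big)\hat\beta_N\,dk\,d\nu,$$
and set $Z:=\chi\sum_N(Z_N+\overline{Z_N})$. We have $\Box Z_N=0$, and the pointwise bound in (i) follows from \eqref{beta}.

Now write $\mathcal J$ as an average of plane waves over the unit circle, and change variables by $\nu'=|\xi|^2/k'$. For fixed $v$, this displays $Z_N$ as the Fourier transform in $(u,y)$ of a smooth function of $(k',\xi)$ supported where $k'\sim|\xi|\sim\mu$. By Plancherel's theorem and \eqref{beta} we obtain the $L^2$ bound in (i). For $|v|\leq5T$, each derivative of this function costs a factor $O(T)$. Integrating by parts,
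$$|\partial^\alpha Z_N|\lesssim T^C\big(T/(|u|+|y|)\big)^j\quad\text{for every }j.$$
Since $U/T=\Lambda=T^{1/C_1}$, all derivatives of $Z_N$ are negligible wherever $\chi\neq1$. This completes the proof of (i).

Freezing $k'=\mu$ and $\nu'=2\mu$ in the amplitude, and using \eqref{beta} again, we also get
\begin{equation}\label{axis}
\sa=\sum_N\beta_N\big(p_Ne^{-i\mu_N\varpi}\be_N+\overline{p_N}e^{i\mu_N\varpi}\overline{\be_N}\big)+O(\Lambda^CT^{-9/5}\langle y\rangle).
\end{equation}

\emph{Step 2: the resonant terms.} Let $\|f\|_{\mathcal H}:=\sum_{|\alpha|+|\beta|\leq6}\|y^\alpha\nabla^\beta f\|_{L^2}$. For $|k-k_N|\leq1/L$ we have $\|\partial_k^j\varphi_{N,k}\|_{\mathcal H}\lesssim\Lambda^{C(j+1)}$. At $k=k_N$ the function $2Nk^{-1/2}$ has value $2k_N$, derivative $-1$ and bounded second derivative. Write $g_L:=g((u-v)/L)$. Since $T/L^2=T^{-1/5}$, Taylor expansion and Plancherel's theorem give, for $|v|\leq5T$,
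\begin{equation}\label{packet}
\|\Psi_N-e^{-ik_N\varpi}g_L\varphi_N\|_{L^2_u\mathcal H}+\|\partial_u\Psi_N+ik_N\Psi_N\|_{L^2_u\mathcal H}\lessapprox L^{1/2}T^{-1/5}.
\end{equation}
Integration by parts in $k$ shows that $\Psi_N$, $\partial_u\Psi_N$ and $\partial_v\Psi_N$ are negligible in $L^2_u\mathcal H$ on the region $|u|\geq U/2$.

Put
$$\psi_0:=\sum_{N=N_0}^\Lambda c_N(v)\Psi_N,\qquad c_N:=k_N^{-1/2}\sin\theta_{N-1}\cos\theta_N,$$
with the conventions $\theta_{N_0-1}=\pi/2$ and $\theta_\Lambda=0$. Call a function an \emph{error} if its $L^2_{u,y}$ norm is $\lessapprox L^{1/2}T^{-6/5}$ for each $v$. Outside the intervals $I_N$ we have $P_0\psi_0=0$, so $P\psi_0$ is an error by (i) and \eqref{axis}.

On $I_N$ only $c_N$ and $c_{N+1}$ are non-zero, and by \eqref{mN}
$$ik_Nc_N'=-\overline{m_N}\theta_N'c_{N+1},\qquad ik_{N+1}c_{N+1}'=-m_N\theta_N'c_N.$$
We have $P_0(c_N\Psi_N)=-c_N'\partial_u\Psi_N$, and $g_L$ is negligible where $|u-v|\geq T^{4/5}$. So \eqref{axis} and \eqref{packet} show that, up to an error,
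\begin{equation}\label{remainder}
P\psi_0=\theta_N'g_L\sum_{j=-1}^2e^{-i(k_N+j\mu_N)\varpi}c^{(j)}r_j\qquad\text{on }I_N.
\end{equation}
Here $c^{(-1)}=c^{(1)}=c_N$, $c^{(0)}=c^{(2)}=c_{N+1}$, and
\begin{align*}
r_{-1}&=\mathsf B_N^*\varphi_N,&r_0&=\mathsf B_N^*\varphi_{N+1}-\overline{m_N}\varphi_N,\\
r_2&=\mathsf B_N\varphi_{N+1},&r_1&=\mathsf B_N\varphi_N-m_N\varphi_{N+1}.
\end{align*}

\emph{Step 3: the non-resonant terms.} For $k=k_N+j\mu_N$ we solve
$$(H_k-2k^2)f_j=r_j.$$
The eigenvalues of the operator on the left are $2\sqrt k(n-k^{3/2})$, $n\geq1$. For $j=0,1$, the function $r_j$ has angular momentum $N+j-1$ and is orthogonal to $\varphi_{N+j}$. Hence it is orthogonal to the kernel, and the other eigenvalues have modulus at least $2\sqrt k$. For $j=-1,2$, note that the second differences of $k\mapsto k^{3/2}$ near $k_N$, with step $\mu_N$, are comparable to $k_N^{-1/2}\mu_N^2\sim1/N$. So $k^{3/2}-(N+j)\sim1/N$, and $k^{3/2}$ is at distance $\gtrsim1/N$ from the integers. In all four cases there is a Schwartz solution with $\|f_j\|_{\mathcal H}\lessapprox1$.

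Define $\psi_1$ on $I_N$ by the right-hand side of \eqref{remainder} with $f_j$ in place of $r_j$, and let $\psi_1=0$ outside these intervals. By \eqref{stationary}, $P_0\psi_1$ cancels \eqref{remainder}, apart from terms in which a derivative falls on $\theta_N'g_Lc^{(j)}$. These have an extra factor $1/L$ and are errors. So is $(P-P_0)\psi_1$, by (i).

Finally put $\psi:=\chi(\psi_0+\psi_1)$. The terms in which a derivative falls on $\chi$ are errors, by the decay in $u$ and the weights in $\mathcal H$. This proves (ii) and the first claim of (iii). The crude bounds in (iii) are immediate from the formulae.
\end{proof}

\section{Linear estimates}\label{linear-sec}

The basic identity in this section is
\begin{equation}\label{flux}
\partial_v|\partial_uw|^2+\partial_u|\nabla w|^2=2\nabla\cdot\Re(\nabla w\,\overline{\partial_uw})-2\Re(P_0w\,\overline{\partial_uw}),
\end{equation}
which also holds with $\Box$ in place of $P_0$. The potential $|y|^2$ does not appear in it. The pulses do contribute, and \eqref{flux} alone only gives a bound exponential in a power of $\Lambda$. The next lemma reduces this to a polynomial.

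\begin{lemma}[No exponential growth]\label{key}
Let $G\in L^2$ have compact support in $\{|u|\leq U,\ -1\leq v\leq5T\}$, and let $w$ be the forward solution of $Pw=G$. Then
$$\|(\partial_uw,\nabla w)\|_{L^2(u\leq U,\,v\leq5T)}\lessapprox T\|G\|_{L^2}.$$
\end{lemma}

\begin{proof}
Put $\gamma:=1/U$. By Proposition \ref{ladder}(i) there is $1\leq M\lessapprox1$ with
\begin{equation}\label{M}
|\nabla^\perp Z|+|\sa|+|\partial_u\sa|\leq M\gamma\langle y\rangle^{-1/2}.
\end{equation}
We may assume that $G$ is smooth. All integrals below are over $-1\leq v\leq5T$, and $\|\cdot\|$ is the $L^2$ norm in all variables.

The solution $w$ is supported in $u\geq-U$ and in a region $|y|^2\leq C'\langle u\rangle$, where $C'$ depends on $G$ and $T$. It solves $P_0w=0$ for $u>U$. Applying \eqref{flux} to $\partial_u^j\nabla^\alpha w$ and inducting on $|\alpha|$, we see that these derivatives grow at most polynomially in $u$. Hence $W:=e^{-\gamma(u+v)}w$ is a Schwartz function of $(u,y)$ for each $v$.

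\emph{Step 1: a weighted identity.} Take the unitary Fourier transform in $u$, so that $\partial_u$ becomes $-ik$, and put $\zeta:=k+i\gamma$. Then
\begin{equation}\label{What}
i\zeta(\partial_v+\gamma+i|y|^2)\hat W+\Delta\hat W=\hat S,\qquad S:=e^{-\gamma(u+v)}G-2i\sa\cdot\nabla W+|\sa|^2W.
\end{equation}
Let $K:=C_0M^2$, with $C_0$ a large absolute constant, and define
$$\omega(k):=\frac1K+\frac1{\max(|k|,K^{-2})},\qquad\mathcal E:=\int\omega\big(|\zeta\hat W|^2+|\nabla\hat W|^2\big).$$
The second term of $\omega$ counts the number of particles. Multiply \eqref{What} by $\omega\,\overline{i\zeta\hat W}$, take real parts, integrate, and discard the non-negative boundary term at $v=5T$. This gives
\begin{equation}\label{identity}
\gamma\mathcal E\leq\Im\langle S,(k\omega)W\rangle+\gamma|\langle S,\omega W\rangle|,
\end{equation}
where functions of $k$ act as Fourier multipliers.

Write $\|f\|_1^2:=\|\zeta f\|^2+\|\nabla f\|^2$. Since $K^{-1}\leq\omega\leq2K^2$, we have $\|W\|_1^2\leq K\mathcal E$. The planar inequality $\int|f|^2/|y|\leq2\|f\|_{L^2}\|\nabla f\|_{L^2}$ gives
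\begin{equation}\label{hardy}
\|\langle y\rangle^{-1/2}f\|\lesssim\gamma^{-1/2}\|f\|_1.
\end{equation}
By \eqref{M} and \eqref{hardy}, the contributions to \eqref{identity} of $G$, of $|\sa|^2W$, and of the last term are together
\begin{equation}\label{easy}
\lesssim K^2\|G\|\|W\|_1+K^4\gamma^{3/2}\mathcal E.
\end{equation}

It remains to bound $\Im\langle-2i\sa\cdot\nabla W,(k\omega)W\rangle$. We split
$$(k\omega)W=K^{-1}i\partial_uW+W-W_0-2W_-,$$
where $W_-:=1_{k<-K^{-2}}W$, and $W_0$ is supported in $|k|\leq K^{-2}$ with $|\hat W_0|\leq2|\hat W|$. The term $W$ contributes nothing, because $i\sa\cdot\nabla$ is symmetric. This is conservation of charge.

\emph{Step 2: the terms $\partial_uW$ and $W_0$.} If $\mathsf b$ is real and $\nabla\cdot\mathsf b=0$, then integration by parts gives
$$\langle\partial_u\mathsf b\cdot\nabla f,f'\rangle=\langle\partial_uf,\mathsf b\cdot\nabla f'\rangle-\langle\mathsf b\cdot\nabla f,\partial_uf'\rangle,$$
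and so
\begin{equation}\label{null}
|\langle\partial_u\mathsf b\cdot\nabla f,f'\rangle|\leq2\|\mathsf b\|_{L^\infty}\|f\|_1\|f'\|_1.
\end{equation}
Take $\mathsf b=\nabla^\perp Z$. Since $\|W_0\|_1\leq2K^{-1}\mathcal E^{1/2}$, the contribution of $W_0$ is $O(MK^{-1/2}\gamma\mathcal E)$.

By symmetry of $i\sa\cdot\nabla$ and an integration by parts in $u$, the contribution of $K^{-1}i\partial_uW$ is at most $K^{-1}|\langle\partial_u\sa\cdot\nabla W,W\rangle|$. Split the last $W$ at $|k|=1$. We have $\|1_{|k|\leq1}W\|_1\leq\mathcal E^{1/2}$ and $\|1_{|k|>1}W\|\leq\mathcal E^{1/2}$. Use \eqref{null} with $\mathsf b=\sa$ for the first piece, and Cauchy-Schwarz for the second. This contribution is then also $O(MK^{-1/2}\gamma\mathcal E)$.

\emph{Step 3: the term $W_-$.} Let $\mathcal U(v)$ be the propagator of $i\partial_vf=(|y|^2-\zeta^{-1}\Delta)f$. It is a contraction on $L^2_y$, since $\Im\zeta>0$. By Mehler's formula its kernel is
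$$\frac{\sqrt\zeta}{2\pi i\sin2z}\exp\Big(\frac{i\sqrt\zeta}4\big(|y-y'|^2\cot z-|y+y'|^2\tan z\big)\Big),\qquad z:=\frac v{\sqrt\zeta}.$$
The partial fraction expansions
$$\sqrt\zeta\cot z=\frac\zeta v+\sum_{n\geq1}\frac{2v}{v^2/\zeta-n^2\pi^2},\qquad\sqrt\zeta\tan z=\sum_{n\geq1}\frac{2v}{(n-\frac12)^2\pi^2-v^2/\zeta}$$
show that the exponential has modulus at most $1$. If $k<0$, then $\Re z^2<0$, and the product formula for the sine gives $|\sin2z|\geq|2z|$. So for $k<0$ the kernel is $O(|\zeta|/v)$. Interpolating, the norm of $\mathcal U(v)$ from $L^{10/7}$ to $L^{10/3}$ is $O((|\zeta|/v)^{2/5})$. As $\langle y\rangle^{-1/2}\in L^5(\R^2)$, it follows that
$$\|\langle y\rangle^{-1/2}\,\mathcal U(v)\langle y\rangle^{-1/2}\|_{L^2\to L^2}\lesssim(|\zeta|/v)^{2/5}\qquad(k<0).$$

By \eqref{What}, $\hat W$ is the convolution in $v$ of $-i\zeta^{-1}e^{-\gamma v}\mathcal U(v)$ with $\hat S$. For the term $G$ we use the contraction property. The rest of $S$, multiplied by $\langle y\rangle^{1/2}$, has norm $O(M\gamma\|W\|_1)$ by \eqref{M} and \eqref{hardy}. Young's inequality and $|\zeta|\geq K^{-2}$ now give
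$$\|\langle y\rangle^{-1/2}W_-\|\lesssim K^2\gamma^{-1}\|G\|+K^2\gamma^{-3/5}\cdot M\gamma\|W\|_1.$$
Hence $|\langle\sa\cdot\nabla W,W_-\rangle|\lesssim K^3\|G\|\|W\|_1+K^4\gamma^{7/5}\mathcal E$.

Collecting \eqref{easy} and Steps 2 and 3, we obtain
$$\gamma\mathcal E\lesssim(MK^{-1/2}+K^4\gamma^{2/5})\,\gamma\mathcal E+K^3\|G\|\|W\|_1,$$
with an absolute implicit constant. If $C_0$ and $C_1$ are large, the first term on the right can be absorbed. Thus $\|W\|_1\lesssim K^4\gamma^{-1}\|G\|$. The weight is comparable to $1$ on the region in the statement, and the lemma follows.
\end{proof}

For $v_1\leq5T$ let $\Omega(v_1):=\Omega\cap\{v\leq v_1\}$. On this set define
\begin{align*}
\|f\|_X&:=\|f\|_{L^\infty_{u,v}H^2_y}+\|\partial_uf\|_{L^\infty_vL^2_uH^2_y}+\|\nabla f\|_{L^\infty_uL^2_vH^2_y},\\
\|f\|_Y&:=\|f\|_{L^2_{u,v}H^2_y}.
\end{align*}
These norms contain no $v$-derivatives, so the channel is small in them despite its rapid oscillation in $v$. Call a smooth function on $\Omega$ \emph{admissible} if it has zero Cauchy data on $\Sigma$, and extends smoothly by zero to $u\leq-U$ and vanishes for $|y|\geq2U$.

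\begin{proposition}[Energy estimates]\label{energy}
For admissible $w$ we have, on $\Omega(v_1)$ and uniformly in $v_1$,
\begin{gather}
\|\partial_uw\|_{L^\infty_vL^2_{u,y}}\lessapprox T^{1/2}\|Pw\|_{L^2},\label{sharp}\\
\|w\|_X\lesssim T^C\|\Box w\|_Y,\qquad\|\Box w\|_Y\lesssim T^C\|Pw\|_Y.\label{crude}
\end{gather}
\end{proposition}

\begin{proof}
Extend $w$ by zero below $\Sigma$ and to all $y$. On $\{u\leq U,\ v\leq v_1\}$ it is the forward solution with source $1_{\Omega(v_1)}Pw$, so Lemma \ref{key} applies. Together with $\|w\|_{L^2}\lesssim U\|\partial_uw\|_{L^2}$ and \eqref{M}, it gives $\|P_0w\|_{L^2}\lessapprox\|Pw\|_{L^2}$. Now \eqref{sharp} follows by integrating \eqref{flux}.

The first bound in \eqref{crude} follows from \eqref{flux} for $\Box$, applied to $\nabla^\alpha w$ with $|\alpha|\leq2$. For the second, note that $[P,\nabla^\alpha]w$ involves only $\partial_u\nabla^\beta w$, $\nabla\nabla^\beta w$ and $\nabla^\beta w$ with $|\beta|<|\alpha|$, and its coefficients are $O(T^C)$ on $\Omega$. By Lemma \ref{key} and induction on $|\alpha|$, the functions $w$, $\partial_uw$ and $\nabla w$ are $O(T^C\|Pw\|_Y)$ in $Y$. These control $(P-\Box)w$.
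\end{proof}

\section{The nonlinear solution}\label{nonlinear-sec}

Our approximate solution of (MKG) is
$$A^*:=A^\ell+\sa,\qquad\phi^*:=\phi^\ell+\delta\psi.$$
Its data do not quite obey the Gauss law. By \eqref{convert}, that law is the contraction of the Maxwell equation with $\partial_u+\kappa\partial_v$. The field $d\sa$ contributes nothing to its left-hand side, since $\sa_u=\sa_v=0$ and $\nabla\cdot\sa=0$. A field $h(u,y)\,du\wedge dv$ contributes $-\frac12\partial_uh$. Let $J'$ be the current of $(A^*,\phi^*)$ minus that of the channel, and put
$$h(u,y):=-2\int_{-\infty}^u(J'_u+\kappa J'_v)(\tilde u,-\kappa\tilde u,y)\,d\tilde u.$$
The integrand is supported in $|\tilde u|,|y|\leq U$. By Proposition \ref{channel}(i), Proposition \ref{ladder}(ii) and \eqref{params},
\begin{equation}\label{h}
|\partial^\alpha h|\lesssim\delta^2T^C\quad\text{for every }\alpha.
\end{equation}
Let $\bu^*$ be the data of $(A^*,\phi^*)$ on $\Sigma$, with $h\,du\wedge dv$ added to the curvature. This changes only $E_3$, and makes $\bu^*$ a data set.

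Let $(A,\phi)$ be the solution with data $\bu^*$ given by Lemma \ref{cauchy}. The vector $\partial_u$ is transverse to $\Sigma$. So, by a gauge transformation which is trivial on $\Sigma$, we may arrange that $A_u=A^\ell_u$ everywhere. In particular $A_u=0$ on $\Omega$. Write
$$A=A^*+b,\qquad\phi=\phi^*+w.$$
On $\Sigma$ we have $b=0$ and $db=h\,du\wedge dv$, and the Cauchy data of $w$ vanish. Hence the Cauchy data of $b_y=(b_1,b_2)$ vanish as well, and $\partial_ub_v=h$ on $\Sigma$.

Outside the causal future of $\Sigma\cap\{u\geq-U,\ |y|\leq U\}$, the solution differs from the channel by a gauge transformation. This transformation is trivial on $\Sigma$ and independent of $u$, so it is the identity. Within $\Omega$, that causal future lies in $|y|\leq U+2\sqrt{12UT}<2U$. Thus $w$, $b_1$ and $b_2$ are admissible.

\begin{proposition}[Stability]\label{stable}
On $\Omega$ we have
\begin{gather}
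\|w\|_X+\|\Box w\|_Y+\|b_v\|_{L^2_vL^\infty_uH^2_y}\lesssim T^C,\label{st1}\\
\|\partial_uw\|_{L^\infty_vL^2_{u,y}}\lessapprox\delta L^{1/2}T^{-1/5}.\label{st2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\sd:=\partial^\alpha A_\alpha=-\frac12\partial_uA_v+\nabla\cdot A_y$ and $\tilde A:=A-|y|^2dv-\sa$. In the gauge $A_u=0$, the equations (MKG) imply
\begin{gather}
\partial_u\sd=J_u=\Im(\phi\overline{\partial_u\phi}),\qquad\Box A_y=\nabla\sd-J_y,\label{maxwell}\\
P\phi=i\tilde A_v\partial_u\phi-2i\tilde A_y\cdot\nabla\phi-i\sd\phi+(2\sa\cdot\tilde A_y+|\tilde A_y|^2)\phi.\label{scalar}
\end{gather}
We do not use the remaining Maxwell equation, which is the only one containing the large component $J_v$ of the current. The channel obeys the same equations with $\sa=0$. We denote its quantities by $\sd^\ell$ and $J^\ell$, and put $\sd':=\sd-\sd^\ell$.

We use the continuity method in $v_1$. Suppose that on $\Omega(v_1)$
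\begin{equation}\label{boot}
\|w\|_X+\|b_y\|_X\leq\delta^{2/3},
\end{equation}
as is the case when $v_1$ is close to $-\kappa U$. By Propositions \ref{channel} and \ref{ladder}, if $C_2$ is large then $\|\phi\|_X+\|\tilde A_y\|_X\lesssim\delta^{2/3}$. We shall repeatedly use that $H^2_y$ is an algebra, and that H\"older's inequality in $u$ or $v$ costs only $T^C$.

Each line parallel to $\partial_u$ enters $\Omega$ either at $u=-U$, where $\sd'=b_v=0$, or on $\Sigma$, where $\sd'=-h/2$ and $b_v=0$. Integrating $\partial_u\sd'=J_u-J_u^\ell$ from there and using \eqref{h}, we get
$$\|\sd'\|_{L^\infty_{u,v}H^2_y}\lesssim T^C\delta^{4/3}.$$
For $\nabla\sd'$ we avoid a loss of derivatives by the identity
$$\nabla J_u=\partial_u\Im(\phi\overline{\nabla\phi})+2\Im(\nabla\phi\,\overline{\partial_u\phi}).$$
The first term integrates to $\Im(\phi\overline{\nabla\phi})$, plus its value at the entry point, where $\phi=\phi^*$. The integral of the second is bounded in $L^2_vL^\infty_uH^2_y$ by a multiple of $\|\nabla\phi\|_Y\|\partial_u\phi\|_{L^\infty_vL^2_uH^2_y}$. The same applies to $J_u^\ell$. Hence
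$$\|\nabla\sd'\|_Y\lesssim T^C\delta^{4/3}.$$
Integrating $\partial_ub_v=2(\nabla\cdot b_y-\sd')$ gives
\begin{equation}\label{bv}
\|b_v\|_{L^2_vL^\infty_uH^2_y}\lesssim T^C\delta^{2/3}.
\end{equation}

By \eqref{maxwell}, $\Box b_y=\nabla\sd'-(J_y-J_y^\ell)-\Box\sa$. The currents are at least quadratic in $\phi$ or $\phi^\ell$, and $\Box\sa$ is negligible. So $\|\Box b_y\|_Y\lesssim T^C\delta^{4/3}$.

The right-hand side of \eqref{scalar} obeys the same bound. For the term $b_v\partial_u\phi$ we pair \eqref{bv} with the $L^\infty_vL^2_uH^2_y$ norm of $\partial_u\phi$. The equation for the channel gives $\|P\phi^\ell\|_Y\lesssim\eps T^C$. Therefore
\begin{equation}\label{Pw}
\|Pw+\delta P\psi\|_Y\lesssim T^C\delta^{4/3}.
\end{equation}
Since $\|P\psi\|_Y\lesssim T^C$, the estimates \eqref{crude} show that the left-hand side of \eqref{boot} is $O(T^C\delta)$. This improves \eqref{boot} if $C_2$ is large. So all these bounds hold on $\Omega$, and \eqref{st1} follows.

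Finally, \eqref{Pw} and Proposition \ref{ladder}(iii) give $\|Pw\|_{L^2}\lessapprox\delta L^{1/2}T^{-7/10}$ if $C_2$ is large. Now \eqref{st2} follows from \eqref{sharp}.
\end{proof}

\section{Conclusion of the proof}\label{end-sec}

It remains to truncate the data $\bu^*$, and to detect the wave packet on the physical time slices.

\subsection*{The data are small}

In the definition of $\bu^*$, replace the data of the channel by the data set $\bu^\ell$ of Proposition \ref{channel}(ii), and replace $h$ by $\chi_0(u/T^2)h$. This does not alter the data on $\B$, which contains the supports of $\sa$ and $\psi$ on $\Sigma$.

By \eqref{convert} and \eqref{h}, the contribution of $h$ to $E_3$ is $O(\kappa T^C)$ with all its derivatives. It is now supported in a set of physical volume $O(\kappa^{-1}T^C)$. So its $H^m$ norm is $O(\kappa^{1/2}T^C)$. The cutoff creates an error in the Gauss law which vanishes on $\B$ and is $O(\kappa^{1/6}T^C)$ in $W^{m,6/5}$. We remove this error by Lemma \ref{div-lemma}, and call the resulting data set $\bu$.

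Each physical component of $F$ or $D\phi$ carries at least one factor $\sqrt\kappa$ relative to the working components. This compensates for the volume element in \eqref{convert}. On $\Sigma$, the supports of $\sa$ and $\psi$ lie in $|v|\leq\kappa U$. So by Proposition \ref{ladder}(i) and the mean value theorem, the pulses contribute $O(\Lambda^CT^{-1/10})$ to $\|\bu\|_m$. By Proposition \ref{ladder}(ii), all derivatives of $\psi$ are $O(1)$ there. Hence the terms containing $\delta\psi$, and the cross term $\sa\phi^\ell$, contribute $O(\delta T^C)$. If $C_1$ and $C_2$ are large, we conclude that
$$\|\bu\|_m\lesssim\Lambda^{-2}\quad\text{and}\quad\|\uA\|_{C^m}\lesssim1\qquad\text{for every }m.$$

Let $\bm_\Lambda$ be the transform of $\bu$ to the Coulomb gauge, with $\lambda=\Delta_x^{-1}\div\uA$. The new potential is the Leray projection of a $C_c^\infty$ field, so it lies in every $W^{m,3}$. Its $L^6$ norm and the $H^m$ norm of its gradient are $O(\|\curl\uA\|_{H^m})$. It follows that $\|\nabla_x\lambda\|_{C^m}\lesssim1$, so multiplication by $e^{i\lambda}$ is uniformly bounded on $H^m$. Also $\|\phi\|_{L^6}\lesssim\|\uD\phi\|_{L^2}$ by the diamagnetic inequality. This proves parts (i) and (ii) of Proposition \ref{main-prop}.

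\subsection*{The norm becomes large}

By Lemma \ref{cauchy}, the solution with data $\bm_\Lambda$ is gauge equivalent on $\Omega$ to the solution $(A,\phi)$ of Section \ref{nonlinear-sec}. Define $C_*$ by $\Lambda^{C_*}=T/\kappa$. A time $t$ in \eqref{big} corresponds to a slice $v=v_0-\kappa u$ with $3T\leq v_0\leq4T$. We parametrise the slice by $(u,y)$, and work on the region $|u|,|y|\leq U$. Put
$$\Theta(u,y):=\kappa\int_0^uA_v(\tilde u,v_0-\kappa\tilde u,y)\,d\tilde u,\qquad f(u,y):=e^{-i\Theta}\phi(u,v_0-\kappa u,y).$$
Since $A_u=0$, \eqref{convert} gives
\begin{equation}\label{Df}
\|\uD^s\phi(t)\|_{L^2_x}\geq2^{-s}\|\partial_u^sf\|_{L^2_{u,y}},
\end{equation}
where the left-hand side refers to the physical field.

By \eqref{st1} and Cauchy-Schwarz in $v$, we have $|\Theta|\lesssim\kappa^{1/2}T^C$. Integrating $\partial_u\partial_vw=\Delta w-\Box w$ in $u$ and using \eqref{st1}, we have $\|\partial_vw\|_{L^\infty_uL^2_{v,y}}\lesssim T^C$. So we may replace $v_0-\kappa u$ by $v_0$ in $w$, and likewise in $\psi$, at a cost of $O(\kappa^{1/2}T^C)$ in $L^2_{u,y}$. The channel contributes $O(\eps T^C)$. With $k:=k_\Lambda$ and $\Psi:=(\chi\Psi_\Lambda)|_{v=v_0}$, Proposition \ref{ladder}(ii) therefore gives
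$$f=\delta k^{-1/2}\Psi+w|_{v=v_0}+O_{L^2}(\eps T^C).$$

The function $\Psi$ is supported in $|u|,|y|\leq U$, and $\|\Psi\|_{L^2}\sim L^{1/2}$. The $u$-frequency of $\Psi_\Lambda$ is within $1/L$ of $k$, and derivatives of $\chi$ are $O(1/U)$. So for each fixed $j$,
$$(i\partial_u/k)^j\Psi=\Psi+O_{L^2}(L^{-1/2}).$$
We pair $f$ with $(i\partial_u/k)^s\Psi$. In the term containing $w$, we integrate by parts once and use \eqref{st2}. This gives
$$\langle f,(i\partial_u/k)^s\Psi\rangle=\delta k^{-1/2}\|\Psi\|_{L^2}^2+O(\delta L\Lambda^CT^{-1/5}),$$
and the first term dominates if $C_1$ is large. On the other hand, the left-hand side has modulus at most $k^{-s}\|\partial_u^sf\|_{L^2}\|\Psi\|_{L^2}$. By \eqref{Df},
$$\|\uD^s\phi(t)\|_{L^2_x}\gtrsim\delta k^{s-1/2}=\Lambda^{(2s-1)/3-C_1C_2}.$$
The exponent exceeds $s/2$ when $s\geq s_0:=6C_1C_2+3$. This gives \eqref{big} for $\Lambda$ large depending on $s$. The proofs of Proposition \ref{main-prop} and Theorem \ref{main} are complete. \qed

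\end{document}
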